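\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\title{THE COMPLEX COBORDISM OF HAMILTONIAN FIBRATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
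\begin{document}
\maketitle

\begin{abstract}
We study when a Hamiltonian fibration has the complex cobordism, and hence the integral cohomology, of a product. The fiber is an arbitrary closed symplectic manifold. First, we show that this always happens over a stably rational, or even retract rational, smooth projective variety. This answers a question of Bai, Pomerleano and Xu. Secondly, we show that it happens locally at a prime $p$ over every finite complex $B$ of dimension at most $\max(4,2p-2)$ for which $H^3(B;\Z)$ has no $p$-torsion. The condition on $H^3$ is necessary, and for $p=2,3,5$ the conclusion fails in dimension $2p+3$. In particular, every smooth projective family over a simply connected projective surface has the integral cohomology of a product.
\end{abstract}

\section{Introduction and Applications}

\subsection{Some History and Motivation}

Let $(M,\omega)$ be a closed connected symplectic manifold and let $M\to P\to B$ be a Hamiltonian fibration, that is, a bundle with structure group $\Ham(M)$. Smooth projective families over simply connected varieties are examples. For those, Blanchard and Deligne \cite{Bl,De} proved that $P$ has the rational cohomology of $B\times M$. Their proof rests on the hard Lefschetz theorem, which is available neither for symplectic manifolds nor with finite coefficients.

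Holomorphic curves provide a substitute. Building on work of Seidel \cite{Se}, Lalonde, McDuff and Polterovich \cite{LMP,Mc} proved the rational splitting over $S^2$. Lalonde and McDuff then asked whether it holds over every base, and they proved the following.

\begin{theorem}[\cite{LM}]
Hamiltonian fibrations split in rational cohomology over spheres, coadjoint orbits and complexes of dimension at most three.
\end{theorem}

Torsion came within reach much later. Abouzaid, McLean and Smith \cite{AMS1} proved the splitting over $S^2$ in every complex oriented cohomology theory; for integral cohomology see also Bai and Xu \cite{BX}. Bai and Pomerleano \cite{BP} extended this to products of Grassmannians. The closest earlier result to ours is the following.

\begin{theorem}[\cite{BPX}, Theorem B]\label{bpx}
Hamiltonian fibrations over a smooth, stably rational projective variety split in cohomology with coefficients in any field.
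\end{theorem}

The same paper treats monotone bases having a nonzero Gromov--Witten invariant with two point constraints, away from the primes dividing that invariant. Two problems remain.
\begin{enumerate}
\item Theorem \ref{bpx} is limited to field coefficients. Its authors ask in \cite[Section 1.2]{BPX} whether the splitting over a stably rational base holds for all complex oriented theories.
\item These theorems use holomorphic spheres in the base. They say nothing about torsion when the base is a surface of general type, or a complex with no geometric structure.
\end{enumerate}

\subsection{Statement of the Results}

We call $P$ $\EE$-\emph{split} if it is indistinguishable from $B\times M$ after smashing with the ring spectrum $\EE$ (Definition \ref{split}). An $MU$-split fibration satisfies
\[
\EE^*(P)\cong\EE^*(B\times M)
\]
as $\EE^*(B)$-modules, for every complex oriented $\EE$. Our first theorem solves the first problem.

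\begin{theorem}\label{rational}
Every Hamiltonian fibration over a smooth, retract rational, complex projective variety is $MU$-split. In particular this holds over stably rational varieties.
\end{theorem}

Our main theorem addresses the second.

\begin{theorem}\label{main}
Let $p$ be a prime and let $B$ be a connected finite CW complex. Suppose that $H^3(B;\Z)$ has no $p$-torsion and that
\[
\dim B\le\max(4,\,2p-2).
\]
Then every Hamiltonian fibration over $B$ is $MU_{(p)}$-split.
\end{theorem}

For a given base the hypotheses hold at all large primes, so the rational splitting is contained in this statement. Our concern, however, is torsion. The range of primes is explicit and does not depend on $M$, whose cohomology may have any amount of $p$-torsion.

\subsection{Applications}

In low dimensions we obtain a complete answer. The necessity in the next result is Example \ref{brauer}.

\begin{corollary}
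Let $B$ be a connected finite complex of dimension at most four. Then all Hamiltonian fibrations over $B$ are $MU$-split if and only if $H^3(B;\Z)$ is torsion free.
\end{corollary}

A smooth morphism between connected smooth projective varieties with simply connected target is a Hamiltonian fibration (see \cite{LM} and \cite[Corollary 1.2]{BPX}). This gives a version of Deligne's theorem which sees torsion.

\begin{corollary}
Let $P\to B$ be such a morphism, with fiber $M$, and let $d=\dim_\C B$.
\begin{enumerate}
\item If $d=2$, then $H^*(P;\Z)\cong H^*(B\times M;\Z)$.
\item If $p>d$ and $H^3(B;\Z)$ has no $p$-torsion, then the Leray spectral sequence with $\mathbb{F}_p$ coefficients degenerates at the second page.
\end{enumerate}
\end{corollary}

\subsection{The Idea of the Proof}

Suppose first that the base is swept out by a family of rational curves with a section, along which the bundle is trivial. Holomorphic lifts of these curves carry cohomology classes from the section to the whole total space. This use of a two-point correspondence goes back to \cite{Se,LMP,Mc}, and the passage from Morava $K$-theories to $MU$ is taken from \cite{AMS1}. We enlarge the family until it contains a curve over which the bundle is trivial. The only holomorphic curves we then have to understand are constant sections.

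Next we show that families of nodal spheres, mapped \emph{continuously} to a simply connected space $B$, detect its cohomology in a range. The space of such maps is a double loop space, and on compact subsets its circle action can be trivialized by making a node. That nodes trivialize the circle action is an idea of Kontsevich, established for operads by Drummond-Cole \cite{DC} and by Oancea and Vaintrob \cite{OV}. We use it to kill the Postnikov invariants of the delooping.

\subsection{Structure of the Paper}

Section \ref{basics} collects formal properties of splittings, and Section \ref{pencils} contains all of the symplectic geometry. Sections \ref{stack} and \ref{circle} are purely topological. The two theorems are proved in Section \ref{proofs}, which ends with examples and a conjecture. An embedding lemma is left to the appendix.

\medskip
\noindent\textbf{Notation.} Once $p$ is fixed we put $R=\Z_{(p)}$, and $N$ stands for any of the groups $R$ and $\Z/p^k$. Spaces are identified with their suspension spectra when they map to spectra. Compact spaces which may fail to be polyhedra are given \v{C}ech cohomology.

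\section{Basics of Splittings}\label{basics}

Throughout this section $M\to P\to B$ is a Hamiltonian fibration over a connected finite complex.

\begin{definition}\label{split}
Let $\EE$ be a ring spectrum. We say that $P$ is $\EE$-\emph{split} if the unit map $\alpha:M_+\to\EE\wedge M_+$ extends to a map $P_+\to\EE\wedge M_+$. \hfill$\blacksquare$
\end{definition}

This does not depend on the choice of fiber, and it is preserved by pullbacks and by ring maps. An extension, together with the projection, gives a map $P_+\to\EE\wedge(B\times M)_+$. By induction over the cells of $B$, it induces an isomorphism
\begin{equation}\label{iso}
\LL^*(B\times M)\cong\LL^*(P)
\end{equation}
for every $\EE$-module $\LL$, and an isomorphism between the spectral sequences of the skeletal filtrations.

\begin{lemma}\label{chromatic}
If $P$ is $L_{K(n)}BP$-split at the prime $p$ for all $n\ge1$, then it is $MU_{(p)}$-split. If it is $MU_{(p)}$-split for all $p$, then it is $MU$-split.
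\end{lemma}

\begin{proof}
The obstruction to extending $\alpha$ is its composite with $\Sigma^{-1}(P/M)\to M_+$. This is the Hurewicz image in $\EE_0(T)$ of a fixed homotopy class of the finite spectrum $T=D(\Sigma^{-1}(P/M))\wedge M_+$. The group $MU_0(T)$ is finitely generated, which gives the second claim.

For the first, there is a ring map $BP\to MU_{(p)}$, so it is enough to consider $BP$. The group $BP_0(T)$ is finitely generated over $R$, so it injects into $(BP^\wedge_p)_0(T)$. By Hovey \cite[Theorem 4.1]{Ho}, the map $BP^\wedge_p\to\prod_{n\ge1}L_{K(n)}BP$ is the inclusion of a wedge summand. Hence the obstruction vanishes.
\end{proof}

\section{Hamiltonian Fibrations over Pencils}\label{pencils}

\subsection{Charts and Gysin Maps}

We need two results from the literature. The first is the existence of global Kuranishi charts.

\begin{theorem}[\cite{AMS1}, \cite{AMS2} Section 4; see also \cite{HS}]\label{chart}
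Let $X$ be a closed symplectic manifold with a tame almost complex structure $J$, and let $A\in H_2(X;\Z)$. The space of stable maps $\Mbar_{0,2}(X,J,A)$ is the zero set of a continuous section $s$ of an orbibundle $\mathcal{E}\to\mathcal{U}$, where $\mathcal{U}$ is the quotient of a manifold by a compact Lie group acting smoothly with finite stabilizers. Both $T\mathcal{U}$ and $\mathcal{E}$ are stably complex, the evaluation maps extend to $\mathcal{U}$, and
\[
\dim\mathcal{U}-\operatorname{rank}\mathcal{E}=\dim X+2c_1(A)-2.
\]
\end{theorem}

In this construction one solves $\bar\partial u+\eta=0$ for a framed curve $u$ and a finite dimensional perturbation $\eta$. The section records $\eta$ and the failure of the framing to be unitary. Consider a curve with smooth domain, no automorphisms and surjective linearized operator. By the implicit function theorem, $\mathcal{U}$ is a manifold near it and $s$ is a linear projection in suitable topological coordinates. This survives the stabilization and smoothing of the chart.

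The second result is Poincar\'e duality for orbifolds in $K(n)$-local theories. The cohomology of $\mathcal{U}$ means Borel cohomology.

\begin{theorem}[\cite{Ch,AMS1,AMS2}]\label{gysin}
Let $\LL$ be a $K(n)$-local module over a complex oriented ring spectrum. Let $e:\mathcal{U}\to V$ be a map from an orbifold as above to a stably complex manifold, which is proper on a closed subset $S$. For every compact polyhedron $V_0\subset V$ there is a map
\[
e_!:\LL^*(\mathcal{U},\mathcal{U}\setminus S)\to\LL^{*+\dim V-\dim\mathcal{U}}(V_0).
\]
It commutes with shrinking $V_0$ and depends only on a neighborhood of $S\cap e^{-1}(V_0)$. When that neighborhood is a manifold, it is the usual Gysin map.
\end{theorem}

The map is the equivariant Pontryagin--Thom collapse, combined with the Thom isomorphism and the inverse of the norm map. The latter is a $K(n)$-local equivalence because the stabilizers are finite \cite{HSad}. The locality properties are those of the collapse.

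\subsection{The Splitting}

\begin{definition}
A \emph{pencil} is a proper holomorphic map $\pi:E\to W$ between connected K\"ahler manifolds, together with a holomorphic section $\sigma$, such that the fiber over some regular value is $\PP^1$. We do not require $W$ to be compact. \hfill$\blacksquare$
\end{definition}

\begin{theorem}\label{pencil}
Let $Q\to E$ be a Hamiltonian fibration over the total space of a pencil, trivial over $\sigma(W)$. Then $Q$ is $MU$-split over every compact connected polyhedron $E_0\subset E$.
\end{theorem}

\begin{proof}
Let $f:E\to B\Ham(M)$ be a classifying map which is constant on $\sigma(W)$. We will freely enlarge $E_0$, and shrink $W$ to a relatively compact connected open set containing $\pi(E_0)$.

\medskip\noindent\textbf{Step 1: a trivial member.} We first reduce to the case in which there is a ball $U\subset W$ such that $\pi^{-1}(U)=\PP^1\times U$, with $\sigma$ at $\infty$, and $f$ is constant on $\pi^{-1}(U)$.

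Let $\nu$ be the normal line bundle of $\sigma$ and let $W'$ be its total space. Let $E'$ be the blow-up of $E\times_WW'$ along the copy of $\sigma(W)$ lying over the zero section. The center has normal bundle $\nu\oplus\nu$, so the exceptional divisor is $W\times\PP^1$. Thus the part of $E'$ over $W\subset W'$ is
\[
E\cup_{W\times\{0\}}(W\times\PP^1).
\]
The proper transform $\sigma'$ of $\sigma$ is a section, and it meets this set in $W\times\{\infty\}$. After shrinking $W'$ around the relevant compact part of $W$, the map $E'\to W'$ is again a pencil.

Let $\lambda\in\pi_2(B\Ham(M))=H_2(B\Ham(M))$ be the class of $f$ on the given regular fiber. Extend $f$ to $W\times\PP^1$ by a map on the second factor which has class $-\lambda$ and sends $0$ and $\infty$ to the base point. Extend it by the constant map on $\sigma'$, and then to a neighborhood. By properness we may shrink $W'$ so that $f$ is defined on all of $E'$. On a smooth fiber close to the given one, $f$ has class $\lambda-\lambda=0$. The family is holomorphically trivial near that fiber, so a homotopy relative to $\sigma'$ makes $f$ constant there. Since $E_0\subset E'$, we may replace $E$ by $E'$.

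\medskip\noindent\textbf{Step 2: the moduli space.} Choose a Hamiltonian connection which is trivial over $\pi^{-1}(U)$, shrinking $U$ if necessary, and let $\tau$ be its coupling form \cite[Chapter 6]{MS}. Define $J$ on $Q$ by lifting the complex structure of $E$ horizontally and choosing an $\omega$-compatible structure on the fibers. We take it to be a product on $M\times\PP^1\times U$. After shrinking $W$, the form $\tau+c\,\omega_E$ tames $J$ for $c\gg0$.

By Lemma \ref{closing}, after shrinking $W$ again and multiplying $W$, $E$ and $Q$ by a small ball, $Q$ is an open subset of a closed symplectic manifold $X$, and $J$ extends to a tame structure on $X$.

Let $A\in H_2(Q)$ be the class of $\{m\}\times\PP^1\times\{w\}$ with $w\in U$, so that $c_1(A)=2$. Let $\mathcal{M}\subset\Mbar_{0,2}(X,J,A)$ be the open set of curves which lie in $Q$ and represent $A$ there. The projection of such a curve to $W$ is holomorphic and has area zero, so it is constant. The curves over a compact subset of $W$ stay in a compact subset of $Q$, and so form a compact subset of $\mathcal{M}$. Hence $\ev_2:\mathcal{M}\to Q$ is proper.

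A curve over $w\in U$ has degree one on $\PP^1$ and $\omega$-area zero, so its image is a constant section of $M\times\PP^1$. Away from the locus where the marked points collide, this part of $\mathcal{M}$ is therefore
\begin{equation}\label{regular}
\{(m,z_1,z_2,w)\in M\times\PP^1\times\PP^1\times U: z_1\ne z_2\},\qquad \ev_i=(m,z_i,w).
\end{equation}
These curves are embedded. They are also regular, since the linearized operator is the standard one on the sum of $\mathcal{O}(2)$ and a trivial bundle.

\medskip\noindent\textbf{Step 3: extending a class.} Take a chart as in Theorem \ref{chart}, and shrink it so that $s^{-1}(0)=\mathcal{M}$ and both evaluation maps take values in $Q$. Put $\KK=L_{K(n)}BP$ and $\LL=\KK\wedge M_+$.

Let $a\in\LL^0(M)$. Pull it back to the hypersurface $Q|_{\sigma(W)}=M\times W$ and apply the Thom isomorphism. This gives a class $\tilde a$ of degree two on $Q$, supported on that hypersurface. With $t_{\mathcal{E}}$ the Thom class of $\mathcal{E}$, define
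\[
\Phi(a)=(\ev_2)_!\big(s^*t_{\mathcal{E}}\cdot\ev_1^*\tilde a\big)\in\LL^0(Q|_{E_0}).
\]
We may assume that $E_0$ contains a point $(0,w)\in\PP^1\times U$, and we compute $\Phi(a)$ on the fiber over it. By Theorem \ref{gysin}, only a neighborhood of $M\times\{(\infty,0,w)\}$ in \eqref{regular} contributes. There $s^*t_{\mathcal{E}}$ is Poincar\'e dual to a class on the manifold \eqref{regular} which is locally a generator. That class is thus the fundamental class multiplied by a unit $\varepsilon\in\KK^0(M)$. The factor $\ev_1^*\tilde a$ imposes $z_1=\infty$, and on this locus $\ev_2$ is a diffeomorphism onto an open set. It follows that
\[
\Phi(a)|_M=\varepsilon\, a.
\]
Hence $\Phi(\varepsilon^{-1}\alpha)$ extends $\alpha$. This holds for all $p$ and $n$, and Lemma \ref{chromatic} completes the proof.
\end{proof}

\section{The Stack of Nodal Spheres}\label{stack}

In this section we attach a double loop space to every simply connected pointed space $B$, and we relate it to pencils.

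\subsection{Families}

\begin{definition}\label{family}
A \emph{family of nodal spheres in} $B$ over a space $L$ consists of the following.
\begin{enumerate}
\item A map $\pi:C\to L$ and a map $\rho:C\to\PP^1$ which are, locally on $L$, pulled back by a continuous map from the universal stable map over some $\Mbar_{0,m}(\PP^1,1)$. The marked points are not part of the data. Each fiber is thus a tree of spheres, and $\rho$ identifies one component, the \emph{root}, with $\PP^1$. We require $|\rho|<1$ at all nodes.
\item A locally constant function from the space of nodes to $\Z$, the \emph{height}, which is strictly increasing along every chain of nodes leading away from the root.
\item A continuous map $f:C\to B$ which sends $\{|\rho|\ge1\}$ to the base point.
\end{enumerate}
An isomorphism is a homeomorphism over $L$ which is biholomorphic on the fibers and preserves these data. We write $\sigma$ for the section $\rho=\infty$. \hfill$\blacksquare$
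\end{definition}

The only purpose of the heights is to make compact families projective.

\begin{lemma}\label{thicken}
Let $B$ be a finite complex, and consider a family over a compact connected polyhedron $L$. Then $f$ factors as $C\to C'\subset E\to B$, where $E\to W$ is a pencil whose fibers are trees of spheres, the last map is constant on the section, and $C'$ is a compact polyhedron which is the preimage of a compact connected polyhedron $L'\subset W$.
\end{lemma}

\begin{proof}
The moduli stack of rooted nodal rational curves with heights is smooth, and so is its universal curve. For $h\in\Z$, let $T_h$ be the divisor on the universal curve swept out by the subtrees lying beyond a node of height $h$. Each such node contributes $+1$ to the degree of $\mathcal{O}(-T_h)$ on the component after it, and $-1$ on the component before it.

Since $L$ is compact, the heights are bounded above by some $h_0$ and take finitely many values, and each fiber has fewer than $b$ nodes for some $b$. The line bundle
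\[
\rho^*\mathcal{O}(c)\otimes\mathcal{O}\Big(-\sum_h b^{\,h_0-h}\,T_h\Big),\qquad c\gg0,
\]
therefore has positive degree on every component of every fiber of $C$. On a tree of spheres such a bundle is very ample and has no $H^1$. Its spaces of sections form a vector bundle on $L$, and a surjection from a trivial bundle onto it embeds all the fibers in one $\PP^k$.

So $C$ is pulled back by a continuous map $L\to\mathcal{H}$, where $\mathcal{H}\subset\Mbar_{0,0}(\PP^k\times\PP^1,(d,1))$ is the open set of embedded curves with a single point over $\infty$. Both $\mathcal{H}$ and its universal curve are smooth quasiprojective varieties, and smooth curves are dense \cite{FP}.

Embed $L$ in some $\C^l$, and hence in $\mathcal{H}\times\C^l$. Extend $f$ by the constant map on the section over $\mathcal{H}\times\C^l$. Since $B$ is an absolute neighborhood retract, $f$ then extends to a neighborhood of $C$. By properness this contains the preimage $E$ of a connected open neighborhood $W$ of $L$. Take for $L'$ a compact connected semialgebraic neighborhood of $L$ in $W$.
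\end{proof}

For an abelian group $A$, summing over the components of a fiber gives a map of sheaves $R^2\pi_*A\to A$. So every family has an integration map
\[
\pi_!:H^n(C;A)\to H^{n-2}(L;A).
\]
It commutes with pullback, and there is a version relative to a subpolyhedron of $L$.

\subsection{The Double Delooping}

Families form a stack on the site of smooth manifolds. Let $Y(B)$ be its homotopy type, that is, the realization of its simplicial groupoid of families over simplices. By \cite{BBP}, homotopy classes of maps $L\to Y(B)$ correspond to concordance classes of families over $L$. This is stated there for manifolds, and it follows for compact polyhedra by passing to open regular neighborhoods.

The circle acts on families by rotating $\rho$. The little discs operad acts as well: given $k$ families and $k$ little discs in $\PP^1$, replace the $i$-th disc by the part $\{|\rho|\le1\}$ of the $i$-th family. Taking homotopy types preserves finite products, so $Y(B)$ is an algebra over the framed little $2$-discs operad. This is functorial for pointed maps and pointed homotopies. The families without nodes give a map of algebras $\Omega^2B\to Y(B)$.

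A single nodal curve can be smoothed, with $f$ extended by retracting onto the nodal fiber. Moreover, the class $f_*[C]\in H_2(B)$ is invariant under concordance. Therefore $\pi_0Y(B)=\pi_2B$, and $Y(B)$ is grouplike.

The recognition principle \cite{May,SW} says that a grouplike algebra over this operad is naturally $\Omega^2$ of a simply connected pointed $S^1$-space. Here $S^1$ acts on pointed maps from $\C\cup\{\infty\}$ by conjugation.

\begin{definition}
Let $Z(B)$ be the localization at $p$ of the double delooping of $Y(B)$. Let $j_B:B\to Z(B)$ be the natural map induced by $\Omega^2B\to Y(B)$. \hfill$\blacksquare$
\end{definition}

Nodes were allowed for the sake of the next lemma.

\begin{lemma}\label{node}
Every map from a compact polyhedron $L$ to $Y(B)$ extends to a map $L\times BS^1\to Y(B)_{hS^1}$ over $BS^1$.
\end{lemma}

\begin{proof}
Represent the map by a family $C$. Consider
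\[
\{(c,t,z)\in C\times[0,1]\times\PP^1: z=t\rho(c)\},
\]
where the equation is read bihomogeneously. With the maps $z$ and $f(c)$, this is a family over $L\times[0,1]$. At $t=1$ it is the given one. At $t=0$ it consists of $C$ attached along $\sigma$ to the origin of a new root, on which $f$ is constant. We give the new node a height below all the others, which is possible because $L$ is compact.

Rotating the new root, and fixing everything else, makes the family at $t=0$ an $S^1$-equivariant map from $L$, with the trivial action, to the stack. Now take homotopy orbits.
\end{proof}

\section{Circle Actions on Double Loop Spaces}\label{circle}

In this section we show that the property in Lemma \ref{node} forces Postnikov invariants to vanish. The spaces $Z(B)$ need not be of finite type, so we use a weak form of vanishing.

\begin{definition}
Let $A$ be an $R$-module. A class in $H^d(X;A)$ is \emph{phantom} if the induced map $H_d(X;N)\to A\otimes N$ is zero for every $N$. \hfill$\blacksquare$
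\end{definition}

A phantom class is zero when the $R$-homology of $X$ is finitely generated in each degree, since the chain complex is then a sum of complexes $R$ and $R\xrightarrow{p^k}R$. It is also zero when $A$ is finite, since $H^d(X;\Z/p^k)=\operatorname{Hom}(H_d(X;\Z/p^k),\Z/p^k)$.

Let $Z$ be a simply connected, $p$-local, pointed $S^1$-space, with a chosen identification $\pi_2Z=R^r$. We write $\Omega' Z\subset\Omega^2Z$ for the union of the components indexed by $\Z^r$. Evaluation at the origin is an equivariant map
\[
\ev:\Omega'Z\to Z.
\]
It is nullhomotopic if one forgets the action, as one sees by moving the origin to $\infty$.

\subsection{Products of Eilenberg--MacLane Spaces}

Call $G$ \emph{elementary} if it is the product of $K(R^r,2)$ and finitely many spaces $K(R,i)$ or $K(\Z/p^k,i)$ with $i\ge3$. We regard it as a topological abelian group with trivial circle action.

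\begin{lemma}\label{elementary}
Let $G$ be elementary and let $0<d\le2p-1$.
\begin{enumerate}
\item If $\pi_iG=0$ for $i>d-2$, then the map $\Sigma^2\Omega^2_0G\to G$ is zero on $H_d(-;N)$.
\item The map $\ev:(\Omega'G)_{hS^1}\to G\times BS^1$ is onto on $H_d(-;N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the wedge of $r$ copies of $S^0$ and, for each remaining factor, a sphere or mod $p^k$ Moore space with homology in degree $i-2$. By the Dold--Thom theorem \cite{DT}, the evident map $\Sigma^2X\to G$ extends to an $R$-homology equivalence $SP^\infty(\Sigma^2X)\to G$.

For a simply connected complex, the quotient $SP^w/SP^{w-1}$ is $(2w-1)$-connected \cite{Ka}. So $H_d(G;N)$ comes from $SP^{p-1}(\Sigma^2X)$. Since $(p-1)!$ is invertible, it comes from $(\Sigma^2X)^{p-1}$. Thus it is spanned by the images of the maps
\[
\mu_w:\tilde H_d\big((\Sigma^2X)^{\wedge w};N\big)\to H_d(G;N),\qquad w\le p-1,
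\]
obtained by restricting the sum map $(\Sigma^2X)^w\to G$ to the top K\"unneth summand.

(1) Let $\ell$ be a primitive root mod $p$. Multiplication by $\ell$ on $G$ acts by $\ell^w$ on the image of $\mu_w$, and by $\ell$ on the reduced homology coming from any suspension. We have $\dim\Sigma^2X<d$, so $w=1$ contributes nothing. The operator $\prod_{w=2}^{p-1}(\ell_*-\ell^w)$ is therefore zero on $H_d(G;N)$. It is invertible on the image of $H_d(\Sigma^2\Omega_0^2G;N)$, so that image is zero.

(2) Let $u$ generate $H^2(BS^1)$, and let $\beta_s$ be dual to $u^s$. Multiplying the fundamental classes of $X$ by the Thom class of the universal line bundle gives a map $X\times BS^1\to(\Omega'G)_{hS^1}$ over $BS^1$. Its evaluation in $G$ is the product of the fundamental classes with $u$. This factors through a map $\varphi:X\wedge\C\PP^\infty\to G$, whose restriction to $X\wedge\C\PP^1$ is $\Sigma^2X\to G$.

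Adding $w$ copies, we see that
\[
\Phi_w:X^w\times BS^1\to G\times BS^1,\qquad (x_1,\dots,x_w,b)\mapsto\Big(\sum_i\varphi(x_i,b),\,b\Big),
\]
factors through $\ev$. Let $y\in\tilde H_*(X^{\wedge w};N)$. The diagonal of $BS^1$ sends $\beta_{w+t}$ to the sum of all $\beta_{s_1}\otimes\dots\otimes\beta_{s_w}\otimes\beta_s$ with $s_1+\dots+s_w+s=w+t$. A term with some $s_i=0$ contributes nothing to $\Phi_{w*}(y\times\beta_{w+t})$, because $\varphi$ factors through the smash product. Every other term has $s\le t$, with equality only when all $s_i=1$. Hence
\[
\Phi_{w*}(y\times\beta_{w+t})\equiv\mu_w(\Sigma^{2w}y)\times\beta_t
\pmod{\textstyle\bigoplus_{s<t}H_*(G;N)\times\beta_s}.
\]
Allowing $w=0$, the classes $\mu_w(\Sigma^{2w}y)$ span $H_*(G;N)$ in degrees up to $d$. Induction on $t$ proves the claim.
\end{proof}

\subsection{Vanishing of the Postnikov Invariants}

\begin{proposition}\label{kinv}
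Let $Z$ be as above. Suppose that, for every $N$, each class in $H_*(\Omega'Z;N)$ is carried by a map $L\to\Omega'Z$ which extends to a map $L\times BS^1\to(\Omega'Z)_{hS^1}$ over $BS^1$. Then the Postnikov invariants of $Z$ of degree at most $2p-1$ are phantom.
\end{proposition}

\begin{proof}
Let $Z_j$ be the $j$-th Postnikov stage, with its induced action. We prove by induction that the equivariant invariants
\[
k_j\in H^{j+2}\big((Z_j)_{hS^1};\pi_{j+1}Z\big),\qquad j+2\le2p-1,
\]
are phantom. They restrict to the ordinary ones. Because the base point is fixed, $Z_2=K(R^r,2)$ with the trivial action. Let $j\ge2$, and assume the claim for the earlier invariants.

\medskip\noindent\textbf{Step 1.} \emph{Every map from a finite complex to $(Z_j)_{hS^1}$ factors, over $BS^1$, through $G\times BS^1$. Here $G$ is elementary with homotopy in degrees at most $j$, and $G\to Z_j$ is a pointed equivariant map which is the identity on $\pi_2$.}

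Indeed, suppose that $G$ has been found for the stage $Z_i$, with $i<j$. The phantom class $k_i$ vanishes on $G\times BS^1$. It also vanishes relative to $BS^1$, which is a retract. So the next stage pulls back to $G\times K(\pi_{i+1}Z,i+1)\times BS^1$, compatibly with base points. A map from a finite complex to the middle factor comes from a finitely generated submodule of $\pi_{i+1}Z$, and this gives the next $G$.

\medskip\noindent\textbf{Step 2.} \emph{The map $H_d(\Omega'Z;N)\to H_d(\Omega'Z_j;N)$ is onto for $d\le j$.}

By translation it is enough to treat the identity components. The map $\Omega^2Z\to\Omega^2Z_{j+1}$ is $j$-connected, so we only need to lift classes to $\Omega^2Z_{j+1}$. By adjunction and Step 1, every class in $\Omega_0^2Z_j$ comes from $\Omega_0^2G$ for some $G$. By Lemma \ref{elementary}(1), the pullback of $k_j$ to $\Sigma^2\Omega^2_0G$ is phantom, and hence zero. So $\Omega_0^2G\to\Omega^2Z_j$ lifts.

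\medskip\noindent\textbf{Step 3.} Let $c\in H_{j+2}((Z_j)_{hS^1};N)$. By Step 1 and Lemma \ref{elementary}(2), we have $c=\ev_*c'$ for a class $c'$ in $(\Omega'Z_j)_{hS^1}$. Suppose that $c'$ is supported over $\C\PP^s\subset BS^1$, with $s\ge1$. Its image relative to the part over $\C\PP^{s-1}$ lies in $H_{j+2-2s}(\Omega'Z_j;N)$. By Step 2, this image comes from a class $y$ on some $L$ as in the hypothesis.

The class $y\times[\C\PP^s]$ maps to $(\Omega'Z)_{hS^1}$, and subtracting its image from $c'$ lowers $s$. Repeating this, we write $c'$ as the sum of a class from $(\Omega'Z)_{hS^1}$ and a class from the fiber $\Omega'Z_j$. The map $\ev$ kills the second summand. So $c$ comes from $Z_{hS^1}$, where $k_j$ vanishes. Thus $k_j$ is phantom.
\end{proof}

\begin{corollary}\label{phantom}
If $B$ is simply connected and $\pi_2B$ is finitely generated with no $p$-torsion, then the Postnikov invariants of $Z(B)$ of degree at most $2p-1$ are phantom.
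\end{corollary}

\begin{proof}
Choose a basis of $\pi_2B$ modulo torsion. The equivariant map $Y(B)\to\Omega'Z(B)$ is onto on components, and it is an $R$-homology equivalence on each of them. So Lemma \ref{node} supplies the hypothesis of Proposition \ref{kinv}.
\end{proof}

\section{The Main Theorems}\label{proofs}

\subsection{Detecting Cohomology by Nodal Spheres}

\begin{theorem}\label{detect}
Let $B$ be a simply connected finite complex such that $H_2(B;\Z)$ has no $p$-torsion. Let $q=p^k$ and $2\le n\le\max(4,2p-2)$. For every nonzero $x\in H^n(B;\Z/q)$ there is a family of nodal spheres over a compact polyhedron with $f^*x\neq0$.
\end{theorem}

\begin{proof}
\textbf{The cases $n=2,3$.} Here $H^n(B;\Z/q)=\operatorname{Hom}(H_nB,\Z/q)$, and the Hurewicz map is onto. So $x$ is detected by a map $S^{n-2}\to\Omega^2B$.

\medskip\noindent\textbf{The case $n=4$.} Let $B'$ be the $3$-skeleton. Choose a mod $q$ cycle on which $x$ is nonzero, and lift it to $c\in H_4(B,B')=\pi_4(B,B')$. The Hurewicz image of $\partial c\in\pi_3B'$ is divisible by $q$. By Whitehead \cite{Wh}, the map $\pi_3B'\to H_3B'$ is onto, and its kernel is generated by the composites $\lambda\circ\eta$, where $\lambda\in\pi_2B'$ and $\eta$ is the Hopf map. Hence
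\[
\partial c=q\gamma+\sum_i\pm\lambda_i\circ\eta\qquad\text{for some }\gamma\in\pi_3B'.
\]
Up to sign and translation, $\lambda\circ\eta\in\pi_1\Omega^2B'$ is the orbit of $\lambda$ under rotation. By Lemma \ref{node}, applied to a point, this orbit is nullhomotopic in $Y(B')$. Thus $\partial c=q\gamma$ in $\pi_1Y(B')$.

We get a family over the Moore space $L=S^1\cup_qe^2$ from three pieces: the loop $\gamma$ over $S^1$, a concordance in $B'$ over an annulus, and the disc $c$ in $\Omega^2B$. Lift $x$ to $H^4(B,B';\Z/q)$. Only the disc then contributes to $\pi_!f^*x$, whose value on the mod $q$ fundamental class of $L$ is $\pm x(c)\ne0$.

\medskip\noindent\textbf{The case $5\le n\le2p-2$.} Put $K=K(\Z/q,n)$, with fundamental class $\iota$, and let $B_x$ be the homotopy fiber of $x:B\to K$. Corollary \ref{phantom} applies to both $K$ and $B_x$.

We first extend $x$ to $Z(B)$. Integrating $\iota$ over families gives a homomorphism
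\[
\pi_nZ(K)=\pi_{n-2}Y(K)\otimes R\to\Z/q,
\]
which is the identity on $\pi_nK$. The Postnikov invariant of degree $n+1$ is phantom, so its image under this homomorphism vanishes. The homomorphism is therefore induced by a class $\tilde\iota\in H^n(Z(K);\Z/q)$, and $j_K^*\tilde\iota=\iota$. Subtracting its pullback along $Z(K)\to Z(*)\to Z(K)$, we may also assume that $\tilde\iota$ vanishes on $Z(*)$.

Let $\tilde x$ be the pullback of $\tilde\iota$ to $Z(B)$. Since $B_x\to K$ is nullhomotopic,
\begin{equation}\label{xtilde}
j_B^*\tilde x=x,\qquad \tilde x|_{Z(B_x)}=0.
\end{equation}

Now suppose that $f^*x=0$ for every family over a compact polyhedron. The set $\{|\rho|\ge1\}$ is a retract of $C$, so $f$ lifts to $B_x$ relative to it. Thus every map from a compact polyhedron to $Y(B)$ lifts to $Y(B_x)$. Applying this to spheres and Moore spaces, we find that $\pi_iZ(B_x)\to\pi_iZ(B)$ is onto, and is onto on the subgroups killed by any given power of $p$. As $B$ is finite, it follows that
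\begin{equation}\label{onto}
H^i\big(B;\pi_iZ(B_x)\big)\to H^i\big(B;\pi_iZ(B)\big)\quad\text{is onto.}
\end{equation}

We claim that $j_B:B\to Z(B)_i$ lifts to $Z(B_x)_i$ for all $i\le n$. Suppose we have a lift at stage $i-1$. It rises to $Z(B_x)_i$, because the obstruction is the pullback of a phantom class to a finite complex. The resulting map to $Z(B)_i$ differs from $j_B$ by an element of $H^i(B;\pi_iZ(B))$, and by \eqref{onto} we can correct the lift.

Taking $i=n$ and using \eqref{xtilde}, we get $x=0$, a contradiction.
\end{proof}

\subsection{Proof of the Splitting Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\Ham(M)$ is connected, $P$ is pulled back from the quotient of $B$ by its $1$-skeleton. Passing to this quotient does not change the torsion of $H_2$, which is the torsion of $H^3$. So we may assume that $B$ satisfies the hypotheses of Theorem \ref{detect}.

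Let $\LL=MU_{(p)}\wedge M_+$, and consider the spectral sequence
\[
H^s\big(B;\LL^t(M)\big)\Rightarrow\LL^{s+t}(P).
\]
Its coefficient groups are finitely generated over $R$. We must show that $\alpha$ is a permanent cycle. If it is not, then for some $r$ with $2\le r\le\dim B$, the element $d_r\alpha$ is represented by a nonzero class $x\in H^r(B;\LL^{1-r}(M))$.

This class stays nonzero under some homomorphism from the coefficients to a group $\Z/p^k$. By Theorem \ref{detect} and Lemma \ref{thicken}, it has nonzero pullback $x'$ to a compact connected polyhedron $C'$, which is the part of a pencil lying over some $L'$. Moreover $\sigma^*x'=0$.

By Theorem \ref{pencil} the bundle is $MU$-split over $C'$. So $x'$ lies in the subgroup hit by the differentials $d_{r'}$ over $C'$ with $2\le r'<r$. By \eqref{iso}, these are the differentials of the untwisted Atiyah--Hirzebruch spectral sequence of $C'$, with coefficients in the $MU_{(p)}$-module of maps from $M_+$ to $\LL$.

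Suppose that $p$ is odd. Then $r'\le2p-3$, and all these differentials vanish. Indeed, the $p$-local stable stems are zero in degrees $1,\dots,2p-4$, so a $p$-local spectrum whose homotopy lies in an interval $[t,t+2p-4]$ is a product of Eilenberg--MacLane spectra. Hence $x'=0$.

Suppose that $p=2$, so that $r\le4$. We have $d_2=0$, since $d_2$ is determined by the action of $\eta$, which is zero on an $MU$-module. The only remaining possibility is that $r=4$ and $x'=d_3y$ with $y\in H^1(C')$. The fibers of $C'\to L'$ are connected and simply connected, so $y$ is pulled back from $L'$, and hence so is $x'$. Since $\sigma^*x'=0$, again $x'=0$.

In both cases we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
We may assume that $\dim B>0$. By definition there are dense Zariski open sets $U\subset B$ and $V\subset\PP^k$, and morphisms $i:U\to V$ and $r:V\to U$ with $ri=\mathrm{id}$. Choose a smooth projective variety, birational over $\PP^k$ and isomorphic to it over $V$, on which $r$ extends to a morphism to $B$. Let $E$ be its blow-up at a point $v\in V$.

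Projection from $v$ makes $E\to\PP^{k-1}$ a pencil. Its section is the exceptional divisor, which $r$ maps to a point. By Theorem \ref{pencil}, $r^*P$ is $MU$-split over $E$.

Resolve the rational map $i:B\dashrightarrow E$ to get a morphism $B'\to E$ from a smooth projective variety. The composite $g:B'\to B$ is birational, and $\alpha$ extends over $g^*P$. Push the extension forward by the Gysin map of $g^*P\to P$, which is complex oriented because $g$ is. The result restricts to $\alpha$ on any fiber over which $g$ is an isomorphism. So $P$ is $MU$-split. (Compare the descent arguments in \cite{LM,BP}.)
\end{proof}

\subsection{Examples and a Conjecture}

Neither hypothesis of Theorem \ref{main} can be dropped.

\begin{example}\label{brauer}
Let $\xi\in H^3(B;\Z)$ have order $p$. By a theorem of Serre \cite{Gro}, $\xi$ is the Brauer class of a $PU(k)$-bundle for some $k$. The associated $\C\PP^{k-1}$-bundle is Hamiltonian, and the hyperplane class transgresses to $\pm\xi$. So it does not split over $\Z_{(p)}$.
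\end{example}

\begin{example}
Let $(G,p)$ be $(G_2,2)$, $(F_4,3)$ or $(E_8,5)$. The generator $x_4\in H^4(BG;\mathbb{F}_p)$ has $Q_1x_4\ne0$, where $Q_1$ is the Milnor operation (see \cite{PY}). This class has odd degree $2p+3$, so it dies on $BT$, where $T$ is a maximal torus. Hence the Hamiltonian fibration $G/T\to BT\to BG$ does not split mod $p$ over the $(2p+3)$-skeleton of $BG$, which is $3$-connected.
\end{example}

We have not determined the exact bound on the dimension. The bases in both examples have $p$-torsion in their homology, and this suggests the following statement, which we have not proved.

\begin{conjecture}
If $B$ is a connected finite complex and $H_*(B;\Z)$ has no $p$-torsion, then every Hamiltonian fibration over $B$ is $MU_{(p)}$-split.
\end{conjecture}

\appendix
\section{Appendix: Closing Up a Symplectic Manifold}

The following lemma let us quote Theorem \ref{chart} for closed targets only.

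\begin{lemma}\label{closing}
Let $Q_0$ be a relatively compact open subset of a symplectic manifold $(Q,\Omega)$. Then the product of $Q_0$ with a small ball of large dimension is symplectomorphic to an open subset of a closed symplectic manifold.
\end{lemma}

\begin{proof}
We may assume that $Q$ is the interior of a compact manifold with boundary. Let $g:Q\to\mathrm{Gr}$ be a map to a complex Grassmannian which classifies $TQ$. Write $[\Omega]-g^*[\omega_{\mathrm{Gr}}]$ as a positive real combination of integral classes, and classify these by maps to projective spaces. We get a map from $Q$ to a product $X_0$ of $\mathrm{Gr}$ and projective spaces, under which a product K\"ahler class $[\omega_0]$ pulls back to $[\Omega]$.

Choose a Hermitian bundle $V\to X_0$ of large rank such that $TX_0\oplus V$ is stably the tautological bundle of $\mathrm{Gr}$. Put $X=\PP(V\oplus\C)$. Adding to $\omega_0$ a small multiple of the Chern form of $\mathcal{O}(1)$ gives a symplectic form on $X$ which restricts to $\omega_0$ on the zero section. The resulting map $Q\to X$ pulls back the symplectic class to $[\Omega]$, and pulls back $TX$ to a bundle stably isomorphic to $TQ$.

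Since the codimension is large, this map is homotopic to an embedding whose differential is homotopic, through monomorphisms, to a symplectic one. In codimension at least four, Gromov's theorem \cite[3.4.2]{Gr} turns such an embedding, with matching cohomology classes, into a symplectic embedding. Its normal bundle is stably trivial and of large rank, hence trivial. The symplectic neighborhood theorem finishes the proof.
\end{proof}

\end{document}
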